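# Lower bound on the localization length exponent in network models on the Kagome and other regular lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the network model on the Kagome lattice (NMKL) has an integer quantum Hall transition, and that its localization length diverges there with exponent $\nu\ge1$. The length is the one measured in simulations, the inverse of the smallest Lyapunov exponent $\gamma_M$ on a cylinder of width $M$. At distance $\delta$ from criticality we obtain $\gamma_M\le(M^{-1}+\delta)^{1-o(1)}$. The result holds on every regular planar network, including the Chalker-Coddington (CC) model, and uses no scaling hypothesis. The usual Harris-Chayes argument does not apply, because the scattering amplitudes are not random. We replace it by an exact inequality: averaged over a suitable coupling of the random phases, the squared distance between the scattering matrices of two networks is at most the sum of the squared distances between their nodes.

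---

*Introduction.* At the integer quantum Hall (IQH) transition [1] the localization length grows without bound as the energy approaches a critical value. The growth is usually described by a power law,

$$\xi\sim|E-E_c|^{-\nu},\tag{1}$$

and experiments point to $\nu\approx2.38$ [2].

Most of what is known about $\nu$ for non-interacting electrons comes from the CC model [3]. Transfer-matrix studies give $\nu\approx2.59$ [4] and $2.62\pm0.06$ [5]. Whether this number is universal is disputed. A proposed conformal field theory has only marginal scaling [6], model-dependent effective exponents have been reported [7], and networks on random graphs give $\nu\approx2.37$ [8]. Gruzberg, Charles, Klümper, Nuding and Sedrakyan [9] tested universality among regular networks by simulating the NMKL, and found $\nu=2.658\pm0.046$. All these values come from fits that assume both a transition and a scaling form.

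Much less has been proved. The CC model has a finite localization length on every cylinder [10] and is localized far from the transition [11]. Localization results also exist for general scattering walks [12]. Delocalization is known for random Landau Hamiltonians and Chern insulators [13,14]. We know of no published proof that the inverse Lyapunov exponent of the CC model or the NMKL diverges at any specified rate.

The standard constraint on $\nu$ in dimension $d$ is the Harris bound $\nu\ge2/d$ [15], in the form proved by Chayes, Chayes, Fisher and Spencer [16]. It does not settle the question, for two reasons. First, its proof needs the disorder distributions at nearby values of the control parameter to overlap. In a network model that parameter is a non-random amplitude, and the ensembles at different amplitudes are disjoint. Second, it bounds a finite-size exponent. The Lyapunov exponent measures a *typical* length, whose exponent can be smaller in disordered systems [17]. The use of the Harris criterion for networks has itself been questioned [18].

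In this paper we overcome both difficulties. We prove that the transition studied in Ref. [9] exists, and that $\nu\ge1$ for the Lyapunov exponent on all regular networks.

*The model.* By a *regular network* we mean a connected periodic planar graph with straight directed links and bounded faces, with two further properties. Four links meet at each node, alternately incoming and outgoing. The graph, with its arrows, is invariant under a rotation by $2\pi/k$ for some $k\ge3$. The NMKL has $k=6$ and the CC model has $k=4$.

The evolution matrix is $\mathcal U_{ll'}=z_l\mathcal S_{ll'}$, where the $z_l=e^{i\phi_l}$ are independent and uniform on the unit circle. At each node $v$ the orthogonal matrix $\mathcal S_v$ gives amplitudes $\pm t$ to right turns and $\pm r$ to left turns, with

$$t=\sin\theta,\qquad r=\cos\theta,\qquad 0\le\theta\le\pi/2.\tag{2}$$

The choice of signs can be absorbed into the phases. The parameter $x$ of Ref. [9] is given by $\tan\theta=\sqrt3\,e^x$.

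A *sample* $\Lambda$ is a finite set of nodes, with some of the links between them declared *intact*. All other links are *cut*. A cut link is an input if it ends in $\Lambda$ and an output if it starts there; it may be both. Eliminating the intact links gives a unitary scattering matrix $S=S^\Lambda$. Its block from inputs $A$ to outputs $B$ is $S_{BA}$. We write $\|\cdot\|$ for the Hilbert-Schmidt norm and $\langle\cdot\rangle$ for the phase average. The Landauer conductance is $g=\|S_{BA}\|^2$.

Fix a cell spanned by two periods $\mathbf a_1,\mathbf a_2$, large enough that links join only equal or touching cells. Let $\tau_L$ be the transmission matrix of a cylinder with $L$ cells along $\mathbf a_1$ and $M$ cells around. Define

$$\gamma_M(\theta)=\limsup_{L\to\infty}\frac{-\langle\ln\|\tau_L\|\rangle}{L},\qquad \xi(\theta)=\liminf_{M\to\infty}\frac1{\gamma_M(\theta)}.\tag{3}$$

For the NMKL the largest singular value of $\tau_L$ is $1/\cosh L\gamma^{(L)}$, where $\gamma^{(L)}$ is the smallest non-negative eigenvalue of $\ln(T_LT_L^\dagger)/2L$ and $T_L$ is the transfer matrix. Thus $\gamma_M$ is the Lyapunov exponent (LE) computed in Ref. [9], up to the unit of width.

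*The coupling procedure.* To compare two networks we do not give them the same phases. We cut all links and restore them one at a time. At each step we shift the new phase in the second network by an amount that depends only on the phases already chosen. This preserves the distribution of the phases, and the shift can be chosen to cancel the resonant amplification of the difference between the networks. Appendix A turns this into the following statement, which holds on any graph and for any unitary nodes.

**Theorem 1.** *Let two samples have the same graph and node matrices $\mathcal S_v$ and $\mathcal S_ve^{iH_v}$, with $H_v$ Hermitian. Their phases can be coupled, each set remaining independent and uniform, so that*

$$\langle\|S-S'\|^2\rangle\le\sum_v\|H_v\|^2.\tag{4}$$

*In particular, changing $\theta$ to $\theta'$ at $N_v$ nodes gives $\langle\|S-S'\|^2\rangle\le2N_v(\theta-\theta')^2$.*

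A sample of size $\ell$ therefore cannot resolve a change $|\theta-\theta'|\ll1/\ell$. Comparing the norm of the perturbation with the level spacing would give only $1/\ell^2$, and would suggest only $\nu\ge1/2$.

*The scaling procedure.* Let $X$ be a block of $\ell\times\ell$ cells and $X^+$ the concentric block of $3\ell\times3\ell$ cells. For a sample with nodes in $X^+$, let $A$ be its inputs that end in $X$, and $B$ its outputs that end outside $X^+$. Put

$$h(Y)=\min(1,\|Y\|)^{1/2},\qquad\Omega_\ell(\theta)=\max_\Lambda\,\langle h(S_{BA})\rangle,\tag{5}$$

and define the critical set

$$\mathcal K=\{\theta:\ \Omega_\ell(\theta)\ge2^{-9}\ \text{for all }\ell\}.\tag{6}$$

Since $|h(Y)-h(Y')|\le\|Y-Y'\|^{1/2}$, Theorem 1 gives

$$|\Omega_\ell(\theta)-\Omega_\ell(\theta')|\le C\,(\ell\,|\theta-\theta'|)^{1/2}.\tag{7}$$

Here and below $c$ and $C$ are positive constants that depend only on the network and the cell. In particular, $\mathcal K$ is closed.

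Appendix B shows that the network is an insulator outside $\mathcal K$, and that a topological index forces $\mathcal K$ to be non-empty. By Eq. (7), at distance $\delta$ from $\mathcal K$ there is appreciable transmission with probability at least $c$ on every scale $\ell\le c/\delta$.

This alone does not bound the LE, which could be dominated by strong barriers between the conducting regions. Appendix C excludes such barriers. It treats minus the logarithm of the Green's function as a passage time, and bounds that time by a recursion over scales.

*Results.* Our main result is the following.

**Theorem 2.** *For every regular network, $\mathcal K$ is a non-empty compact subset of $(0,\pi/2)$, and:*

*(i) If $\theta\notin\mathcal K$, then $\liminf_{M\to\infty}\gamma_M(\theta)>0$.*

*(ii) Let $\delta=\operatorname{dist}(\theta,\mathcal K)$ and $\lambda=\min(M,1/\delta)$. If $\lambda\ge C$, then*

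$$\gamma_M(\theta)\le\frac1\lambda\,\exp\!\Big(C\sqrt{\ln\lambda\,\ln\ln\lambda}\Big).\tag{8}$$

Thus $\mathcal K$ is exactly the set on which $\xi=\infty$, regardless of the choices made in Eqs. (5) and (6). Near any $\theta_c\in\mathcal K$,

$$\xi(\theta)\ge|\theta-\theta_c|^{-1+o(1)}.\tag{9}$$

Whenever a power law (1) holds in $\theta$ or in $x$, its exponent therefore satisfies

$$\nu\ge1.\tag{10}$$

At finite width, the dimensionless LE $\Gamma=M\gamma_M$ is at most $M^{o(1)}$ throughout the window $|\theta-\theta_c|\le1/M$.

Theorem 1 also constrains finite samples directly. For any graph, any leads and any two patterns of node angles, the triangle inequality gives

$$\big|\langle g\rangle^{1/2}-\langle g'\rangle^{1/2}\big|^2\le2\sum_v(\theta_v-\theta_v')^2.\tag{11}$$

The dependence on the number of nodes cannot be improved in this generality. A chain of scatterers with reflection amplitude $\sin\theta$ has LE $-\ln\cos\theta\approx\theta^2/2$ [19], so its conductance changes by order one when $N_v\theta^2\sim1$.

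*Conclusions and outlook.* The Kagome network has a true localization transition, and its exponent obeys the same lower bound as that of the CC model and of every other regular network. The bound applies to the quantity fitted in Ref. [9], with amplitudes that are not random.

We have not derived the value $\nu\approx2.6$, nor proved that the exponents of different lattices are equal. We have also not shown that $\mathcal K$ is a single point or that $\nu$ is finite, so the scenario of Ref. [6] remains possible. Each step of our coupling gains a term, $-\alpha^2$ in Eq. (A4), which we discard. A lower bound on the accumulated gain would be a natural route to the strict inequality $\nu>1$.

## Appendix A: Coupling of two networks

*Restoring one link.* Let a cut link correspond to the last row and column of $S$. Restoring it with phase $z$ replaces $S$ by its Livšic characteristic function [20]:

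$$S=\begin{pmatrix}S_0&u\\v^\dagger&\rho\end{pmatrix}\ \longmapsto\ \Phi_z(S)=S_0+w\,uv^\dagger,\qquad w=\frac z{1-\rho z}.\tag{A1}$$

Unitarity gives $|u|^2=|v|^2=1-|\rho|^2$. If $|\rho|=1$, then $\Phi_z(S)=S_0$. Otherwise

$$\langle w\rangle_z=\langle w^2\rangle_z=0,\qquad\langle|w|^2\rangle_z=1/|v|^2.\tag{A2}$$

Let $\Lambda'$ be a subsample of $\Lambda$, obtained by removing nodes and cutting links. Let $a$ be an input and $b$ an output of both. Conditioning on the phases of the intact links of $\Lambda'$, we have

$$\langle S^\Lambda_{ba}\,|\,\Lambda'\rangle=S^{\Lambda'}_{ba},\qquad\big\langle\ln|S^\Lambda_{ba}|\ \big|\,\Lambda'\big\rangle\ge\ln|S^{\Lambda'}_{ba}|.\tag{A3}$$

To see this, add the missing nodes with their links cut, and restore links one at a time. Each entry of $\Phi_z$ is analytic in the closed unit disc, and $\Phi_0=S_0$. The mean value property and Jensen's formula give the two statements.

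*The contraction.* Let $d_U$ be the geodesic distance on the unitary group in the Hilbert-Schmidt metric. Then $d_U(S,S')\ge\|S-S'\|$, and $d_U(S,S')=\|H\|$ when $iH$ is the principal logarithm of $S^\dagger S'$.

**Lemma 1.** *Let $S'=Se^{iH}$, and let $\alpha$ be the last diagonal entry of $H$. Then*

$$\big\langle d_U\big(\Phi_z(S),\Phi_{ze^{-i\alpha}}(S')\big)^2\big\rangle_z\le\|H\|^2-\alpha^2.\tag{A4}$$

*Proof.* Consider the path $S(s)=Se^{isH}\operatorname{diag}(1,\dots,1,e^{-is\alpha})$ for $0\le s\le1$. Its image $\Phi(s)=\Phi_z(S(s))$ joins the two matrices in Eq. (A4). The last factor removes one diagonal entry from the generator:

$$Q=-iS(s)^\dagger\dot S(s)=\begin{pmatrix}Q_0&q\\q^\dagger&0\end{pmatrix},\qquad\|Q\|^2=\|H\|^2-\alpha^2.$$

Take $s$ with $|\rho(s)|<1$ and put $y=wv^\dagger$. Equation (A1) is equivalent to

$$\begin{pmatrix}1&0\\0&z\end{pmatrix}S(s)\begin{pmatrix}1\\y\end{pmatrix}=\begin{pmatrix}\Phi\\y\end{pmatrix},$$

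which also shows that $\Phi$ is unitary. Differentiate this identity in $s$, and multiply each side on the left by the adjoint of the undifferentiated side. The terms $y^\dagger\dot y$ cancel, leaving

$$-i\Phi^\dagger\dot\Phi=Q_0+w\,qv^\dagger+\bar w\,vq^\dagger.$$

The resonant term proportional to $|w|^2$ is absent because of the zero in $Q$. By Eq. (A2) the three remaining terms are orthogonal on average, so

$$\langle\|\dot\Phi\|^2\rangle_z=\|Q_0\|^2+2|q|^2=\|Q\|^2.$$

Now use $d_U^2\le\int_0^1\|\dot\Phi\|^2ds$.

It remains to treat $|\rho|=1$. The function $|\rho(s)|^2$ is real analytic. If it equals one at finitely many $s$, then $\Phi(s)$ is smooth for all but finitely many $z$, and the argument stands. If it is identically one, then $\Phi=S_0(s)$ and $\|\dot\Phi\|\le\|Q\|$. ∎

*Proof of Theorem 1.* With all links cut, the two scattering matrices are direct sums of node matrices, so $d_U^2\le\sum_v\|H_v\|^2$. Restore the intact links in a fixed order. At link $l$, compute $H$ from the principal logarithm for the current pair of matrices. Draw a fresh uniform $z_l$ and set $z_l'=z_le^{-i\alpha}$.

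Given the earlier phases, both $z_l$ and $z_l'$ are uniform. Each network therefore has independent uniform phases. By Lemma 1, $\langle d_U^2\rangle$ never increases, which proves Eq. (4). Changing $\theta$ multiplies a node matrix by a rotation through $\pm(\theta-\theta')$, for which $\|H_v\|^2=2(\theta-\theta')^2$. ∎

## Appendix B: Insulating phases and existence of the transition

The first part of this appendix adapts finite-volume fractional moment criteria [21], with Hilbert-Schmidt norms as in Ref. [22]. The second part uses Kitaev's flow of a unitary matrix [23].

*Samples in series.* Divide the nodes of a sample into two parts, with inputs $A$ in the first and outputs $B$ in the second. Let $F$ be the intact links from the first part to the second. Let $\tau_1$ be the transmission of the first part from $A$ to $F$, and $\tau_2$ that of the second from $F$ to $B$.

**Lemma 2.** $\langle h(S_{BA})\rangle\le16\,\langle h(\tau_1)\rangle\langle h(\tau_2)\rangle.$

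*Proof.* Multiply all phases on $F$ by a further uniform phase $\zeta$, which does not change their distribution. Absorbing the other phases of the connecting links into the blocks, we have

$$S_{BA}=\zeta\,\tau_2(1-\zeta R)^{-1}\tau_1,$$

where $R$ is the product of the two reflection blocks. Unitarity of the parts gives $\tau_1\tau_1^\dagger\le1-RR^\dagger$ and $\tau_2^\dagger\tau_2\le1-R^\dagger R$. Either inequality makes the following sum telescope:

$$\langle\|S_{BA}\|^2\rangle_\zeta=\sum_{n\ge0}\|\tau_2R^n\tau_1\|^2\le\min(\|\tau_1\|^2,\|\tau_2\|^2).\tag{B1}$$

For any contraction $R$, the function $f(\zeta)=u^\dagger(1-\zeta R)^{-1}u$ has non-negative real part in the disc. Hence $|f|^{1/2}\le\sqrt2\operatorname{Re}f^{1/2}$, and the mean value property gives $\langle|f|^{1/2}\rangle_\zeta\le\sqrt2\,|u|$. Polarization for unit vectors, followed by rescaling, yields

$$\big\langle|u^\dagger(1-\zeta R)^{-1}v|^{1/2}\big\rangle_\zeta\le4\sqrt2\,(|u||v|)^{1/2}.\tag{B2}$$

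Let $x,y$ be independent standard complex Gaussian vectors. For any matrix $Y$, $\mathbb E|x^\dagger Yy|^2=\|Y\|^2$ and $\mathbb E|x^\dagger Yy|^4\le4\|Y\|^4$. Hölder's inequality then gives $\|Y\|^{1/2}\le2\sqrt2\,\mathbb E|x^\dagger Yy|^{1/2}$. Using Eq. (B2) with $u=\tau_2^\dagger x$ and $v=\tau_1y$, we obtain

$$\langle\|S_{BA}\|^{1/2}\rangle_\zeta\le16\,\|\tau_1\|^{1/2}\|\tau_2\|^{1/2}.\tag{B3}$$

Apply Eq. (B3) if both norms are at most one, and Eq. (B1) with $h\le1$ otherwise. In each case $\langle h(S_{BA})\rangle_\zeta\le16\,h(\tau_1)h(\tau_2)$, and the two factors are independent. ∎

*Proof of Theorem 2(i).* Suppose $\Omega_\ell<2^{-9}$. Work in the plane or on a cylinder with $M>5\ell$, and measure distances between cells in the maximum norm. Let $\eta(n)$ be the supremum of $\langle h(S_{BA})\rangle$ over all samples and all $\ell\times\ell$ blocks $X$, where $A$ ends in $X$ and $B$ starts more than $n$ cells from $X$.

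For $n\ge2\ell$, apply Lemma 2 with the nodes in $X^+$ as the first part. Then $\langle h(\tau_1)\rangle\le\Omega_\ell$, and the links $F$ end in the 16 blocks around $X^+$. Since $h$ is subadditive, $\eta(n)\le256\,\Omega_\ell\,\eta(n-2\ell)$. As $\eta\le1$,

$$\eta(n)\le2^{-\lfloor n/2\ell\rfloor}.\tag{B4}$$

On the cylinder, $\langle h(\tau_L)\rangle\le M\eta(L-2)$ and $\|\tau_L\|\le\sqrt{CM}\,h(\tau_L)^2$. Jensen's inequality gives $\gamma_M\ge(\ln2)/\ell$. ∎

*The critical set is not empty.* At $\theta=0$ and $\theta=\pi/2$ waves circle single faces, so $\Omega_\ell=0$ for large $\ell$. Neither endpoint lies in $\mathcal K$.

Suppose that $\mathcal K$ is empty. Finitely many of the open sets $\{\theta:\Omega_\ell<2^{-9}\}$ then cover $[0,\pi/2]$. By Eq. (B4),

$$\langle|S_{ba}|^2\rangle\le Ce^{-c|a-b|}\tag{B5}$$

for all samples and all $\theta$. Here and below the position of a link is that of its end node.

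Draw a horizontal line along $\mathbf a_1$ that avoids the nodes, and choose an origin on it inside a face. Let $\Lambda_n$ consist of the nodes above the line within distance $n$ of the origin, with all links between them intact. For links $a$ and $b$ crossing the line upward and downward, $S^{\Lambda_n}_{ba}$ is a bounded martingale by Eq. (A3). The limits form a contraction $S$, which by Eq. (A3) does not depend on the origin.

By Eq. (B5), the mean probability of passing from a fixed $a$ to the curved boundary of $\Lambda_n$ tends to zero uniformly in $\theta$. Also $\langle|S_{ba}|^2\rangle\ge\langle|S^{\Lambda_n}_{ba}|^2\rangle$. It follows that every column of $S$ has norm one almost surely, and that these averages converge uniformly in $\theta$. The same argument applies to rows. Hence $S$ is unitary, and $\langle|S_{ba}|^2\rangle$ is continuous in $\theta$ and obeys Eq. (B5).

Let $\Pi$ project on links that cross the line to the right of the origin, and set

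$$W=\|\Pi S(1-\Pi)\|^2-\|(1-\Pi)S\Pi\|^2.\tag{B6}$$

Both terms have finite mean. Regard $Y=\Pi S\Pi$ as a map from right inputs to right outputs. Then

$$W=\operatorname{tr}(1-YY^\dagger)-\operatorname{tr}(1-Y^\dagger Y)=\dim\ker Y^\dagger-\dim\ker Y$$

is an integer. Clockwise and counterclockwise faces alternate along the line, and so do inputs and outputs. Moving the origin by a period thus adds equally many of each and leaves the index unchanged. By ergodicity $W$ is non-random. So $W=\langle W\rangle$ is a continuous integer-valued function of $\theta$, and must be constant.

At $\theta=0$ and $\theta=\pi/2$, however, $W$ is the total clockwise winding number about the origin of the loops that the waves follow. These loops are the counterclockwise faces at $\theta=0$ and the clockwise faces at $\theta=\pi/2$. The origin lies in exactly one face, so $W(\pi/2)-W(0)=1$. This contradiction shows that $\mathcal K\ne\emptyset$. ∎

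## Appendix C: Details of the scaling procedure

We now prove Theorem 2(ii). The analogy behind the proof is near-critical first-passage percolation [24]. The recursion over scales is in the spirit of the bounds on passage times by Chayes [25] and Cerf [26].

Set $n_*=\lfloor c_0\lambda\rfloor$ with $c_0$ small. By Eq. (7),

$$\Omega_\ell(\theta)\ge2^{-10}\qquad\text{for all }\ell\le n_*.\tag{C1}$$

For large $\lambda$, both $r$ and $t$ are bounded away from zero. Let $\Lambda$ be a box of $C_0n_*\times C_0n_*$ cells with all internal links intact. The constant $C_0$ is large and independent of $c_0$. Let $N$ be the number of links touching $\Lambda$. On these links define $G=(1-\mathcal U)^{-1}$, using only the nodes of $\Lambda$.

*The Green's function.* For $a\ne b$, cut both links and let $\hat S$ be the $2\times2$ block of the scattering matrix on $\{a,b\}$. Entries with a missing input or output are zero. Then

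$$G_{ba}=\frac{z_b\hat S_{ba}}{\det[1-\operatorname{diag}(z_a,z_b)\hat S]}.\tag{C2}$$

Since $\hat S$ is a contraction, the determinant has modulus at most 4, and the logarithm of its modulus has zero mean over $z_a,z_b$. Equation (A3) now has two consequences. The quantity $\mathcal D(a,b)=-\langle\ln|G_{ba}|\rangle$ does not increase when $\Lambda$ is enlarged. Also, if $a$ is an input and $b$ an output of a subsample $\Lambda'$, then

$$\big\langle\ln|G_{ba}|\ \big|\,\Lambda'\big\rangle\ge\ln|S^{\Lambda'}_{ba}|.\tag{C3}$$

We need two pointwise bounds. Both use the elementary inequality $|p+qz|\ge\frac12\max(|p|,|q|)\,|z-z_1|$, valid for $|z|=1$ with a suitable unimodular $z_1=z_1(p,q)$.

Let $a,l,b$ be distinct and $z=z_l$. The phase $z$ enters $\mathcal U$ through a term of rank one, so

$$G_{ba}=\beta_0+\beta_1\beta_2w,\qquad G_{la}=\beta_1w,\qquad G_{bl}=\frac{\beta_2}{1-\rho z}.$$

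Here $w$ is as in Eq. (A1), $|\rho|\le1$, and $\rho$ and the $\beta_j$ do not depend on $z$. With $\kappa=\beta_0/(\beta_1\beta_2)$,

$$|G_{ba}|=|1-\rho z|\,|\kappa+(1-\kappa\rho)z|\,|G_{bl}G_{la}|.$$

Since $\max(|\kappa|,|1-\kappa\rho|)\ge\frac12$, we get

$$|G_{ba}|\ge\tfrac18|z-z_1||z-z_2|\,|G_{bl}G_{la}|,\tag{C4}$$

where $z_1,z_2$ depend only on the other phases. If $\beta_1\beta_2=0$ this is trivial.

Next let $b$ follow $a$ at a node, and let $z$ be the phase of the other incoming link. By Eq. (A1), $\hat S_{ba}=\mathcal S_{ba}+\beta w$ with $\beta$ independent of $z$. Equation (C2) gives

$$|G_{ba}|\ge\tfrac1{16}\min(r,t)\,|z-z_1|.\tag{C5}$$

Finally, Eq. (B2), applied to a common phase on all links, gives $\langle\|G\|_{\rm op}^{1/2}\rangle\le6N^2$ for the operator norm.

*Passage times.* Put $\Delta=30\ln N$. Call a configuration *good* if

- $\|G\|_{\rm op}\le e^\Delta$,
- $|G_{ba}|\ge e^{-\Delta}|G_{bl}G_{la}|$ for all distinct $a,l,b$,
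- $|G_{ba}|\ge e^{-\Delta}$ whenever $b$ follows $a$ at a node of $\Lambda$.

By the preceding estimates each single condition fails with probability at most $CN^{-15}$. A configuration is therefore good with probability at least $1-CN^{-12}$.

Define $d(a,a)=0$ and $d(a,b)=\Delta-\ln|G_{ba}|$ for $a\ne b$. For sets, let $d(A,B)$ be the minimum over pairs. In a good configuration $d$ is non-negative, obeys the directed triangle inequality, and is at most $2\Delta$ for consecutive links.

For disjoint sets of links $A,B$, let $E_{AB}$ be the event that either $\|G\|_{\rm op}>e^\Delta$, or $|G_{ba}|<e^{-\Delta}$ for all $a\in A$ and $b\in B$. A singular $1-\mathcal U$ counts as the first case.

**Lemma 3.** *For every integer $m\ge1$,*

$$\mathbb P\big(\text{good and }d(A,B)\ge5m\Delta\big)\le\mathbb P(E_{AB})^m.$$

*Proof.* We use the van den Berg-Kesten-Reimer inequality [27] in its form for continuous variables [28]. Consider finitely many independent uniform variables and a Borel event $E$. A set of variables *certifies* $E$ in a configuration if every configuration agreeing with it on that set lies in $E$. The inequality says that $m$ disjoint certifying sets exist with probability at most $\mathbb P(E)^m$. No monotonicity is required.

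Take a good configuration with $d(A,B)\ge5m\Delta$. For $j=0,\dots,m-1$ put

$$I=\{l:d(A,l)\le5j\Delta\},\qquad O=\{l:d(A,l)\ge5(j+1)\Delta\}.$$

Then $A\subset I$ and $B\subset O$. The remaining links form a shell, and the $m$ shells are disjoint. We show that each shell certifies $E_{AB}$.

Write $Z=\operatorname{diag}(z_l)$, and let $R$ be the restriction of $GZ=(Z^{-1}-\mathcal S)^{-1}$ to $I\cup O$. Let $P$ be its block from $I$ to $O$. By the triangle inequality the entries of $P$ are at most $e^{-4\Delta}$, so $\|P\|_{\rm op}\le Ne^{-4\Delta}$.

Change the phases on $I\cup O$ arbitrarily, and mark the new quantities with primes. We may assume $\|G'\|_{\rm op}\le e^\Delta$, since otherwise $E_{AB}$ holds. The diagonal matrix $V=Z'^{-1}-Z^{-1}$ is supported on $I\cup O$ and has operator norm at most 2. The resolvent identity gives

$$(1+RV)R'=R,\qquad(1+RV)^{-1}=1-R'V.$$

This inverse has operator norm at most $3e^\Delta$. Hence $Y=1+(R-P)V$ is invertible, with $\|Y^{-1}\|_{\rm op}\le6e^\Delta$, and

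$$R'=Y^{-1}(R-P)+Y^{-1}P(1-VR').$$

Both $R-P$ and $Y$ preserve the subspace of vectors supported on $I$. The first term therefore has no block from $I$ to $O$. The second has operator norm at most $18Ne^{-2\Delta}<e^{-\Delta}$. So $E_{AB}$ holds in the new configuration. ∎

*Connecting two small discs.* Take integers $\ell\le n_*$ and $1\le\sigma\le c\ell$. Let $\Lambda'$ be a sample attaining the maximum in Eq. (5). By Eq. (C1), with probability at least $2^{-11}$ its block in Eq. (5) has norm at least $2^{-22}$. For large $N$ that block then has an entry $|S^{\Lambda'}_{ba}|\ge N^{-2}$, with $c\ell\le|a-b|\le C\ell$.

Cover the sample and its outputs by $C(\ell/\sigma)^2$ discs of radius $\sigma$. For some fixed pair of discs $A,B$, the event $F$ that such an entry exists with $a\in A$ and $b\in B$ satisfies

$$\mathbb P(F)\ge c(\sigma/\ell)^4\ge N^{-3}.$$

The vector $\mathbf u$ between the centers obeys $c\ell\le|\mathbf u|\le C_1\ell$, where we take $C_1\ge1$. The same holds for every copy of $\Lambda'$ and its discs inside $\Lambda$ under the translations and rotations of the network.

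On $F$, choose such a pair $a,b$ using only the phases of $\Lambda'$. Equation (C3) gives $\langle\ln|G_{ba}|\mid F\rangle\ge-2\ln N$. By Jensen's inequality, the positive part of $\ln\|G\|_{\rm op}$ has conditional mean at most $2\ln(1+6N^5)\le11\ln N$. The negative part of $\ln|G_{ba}|$ thus has conditional mean at most $13\ln N$. By Markov's inequality, $|G_{ba}|\ge e^{-\Delta}$ with conditional probability at least $\frac12$. Therefore

$$\mathbb P(E_{AB})\le1-c(\sigma/\ell)^4.$$

Apply Lemma 3 with $m=\lceil C(\ell/\sigma)^4\ln N\rceil$. There are at most $CN^2$ choices of $\ell$, $\sigma$ and the copy. Outside an event of probability $CN^{-10}$, the configuration is good and all these choices satisfy

$$d(A,B)\le C(\ell/\sigma)^4\ln^2N.\tag{C6}$$

*Recursion over scales.* Fix such a configuration. For $1\le n\le n_*$, let $D(n)$ be the maximum of $d(a,b)$ over pairs with $|a-b|\le n$ and with $b$ at least $C_2n$ from the boundary of $\Lambda$. The constant $C_2$ is large enough that all paths and copies used below lie in $\Lambda$.

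Any link can be bypassed in the opposite direction by going around a face. So $a$ is joined to $b$ by a directed path of at most $Cn$ links, and

$$D(n)\le Cn\ln N.\tag{C7}$$

Let $\mu\ge2$ and $n\ge C_3\mu$, with $C_3$ large. Put $\sigma=\lfloor\epsilon n/\mu\rfloor$, with $\epsilon$ a small constant. We move from $a$ toward $b$ in steps.

Suppose the current link $y$ is at distance $s\in(n/\mu,n]$ from $b$. Choose $\ell=\lfloor s/2C_1\rfloor$, so that $cs\le|\mathbf u|\le s/2$. Use the rotational symmetry to bring $\mathbf u$ within $60^\circ$ of the direction from $y$ to $b$. Then translate the copy so that the center of $A$ is within $\sigma$ of $y$.

Equation (C6) supplies $a'\in A$ and $b'\in B$ with $d(a',b')\le C\mu^4\ln^2N$. Since $|a'-y|\le2\sigma\le n/\mu$, we also have $d(y,a')\le D(n/\mu)$. By the law of cosines,

$$|b'-b|\le s-\tfrac14|\mathbf u|+2\sigma\le(1-c)s$$

for small $\epsilon$. Continue from $b'$. After at most $C\ln\mu$ steps the distance to $b$ is at most $n/\mu$. The triangle inequality gives

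$$D(n)\le C\ln\mu\,\big[D(n/\mu)+\mu^4\ln^2N\big].\tag{C8}$$

Choose $\ln\mu=\sqrt{\ln\lambda\,\ln\ln\lambda}$. Iterate Eq. (C8) at most $\ln\lambda/\ln\mu$ times, and finish with Eq. (C7). The result is

$$D(n_*)\le D_*:=\exp\!\Big(C\sqrt{\ln\lambda\,\ln\ln\lambda}\Big).\tag{C9}$$

*The Lyapunov exponent.* Let $b$ be central in $\Lambda$ and $0<|a-b|\le n_*$. Outside the exceptional event, $-\ln|G_{ba}|\le D_*$. To control that event, apply Eqs. (C4) and (C5) along a self-avoiding directed path from $a$ to $b$. They bound $-\ln|G_{ba}|$ by a sum of at most $Cn_*$ terms $C-\ln|z-z_j|$, each with bounded second moment. By the Cauchy-Schwarz inequality the exceptional event contributes at most $Cn_*N^{-5}$ to the mean. Hence $\mathcal D(a,b)\le D_*+1$.

For small $c_0$ the box fits on the cylinder of width $M$. Since $\mathcal D$ does not increase when the sample is enlarged, the bound holds in any long cylinder containing the box. Averaging the logarithm of Eq. (C4) there gives

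$$\mathcal D(a,b)\le\mathcal D(a,l)+\mathcal D(l,b)+\ln8.\tag{C10}$$

Place links along the axis at intervals of $n_1=\lfloor n_*/|\mathbf a_1|\rfloor$ cells, staying one box length away from the ends. Join the first link to an input $a$ on the left, and the last to an output $b$ on the right, by directed paths of length bounded independently of $L$. By Eqs. (C5) and (C10), these paths add at most a constant $C_M$ that does not depend on $L$. Since $\|\tau_L\|\ge|G_{ba}|$,

$$-\langle\ln\|\tau_L\|\rangle\le\frac L{n_1}\,(D_*+1+\ln8)+C_M.$$

Dividing by $L$ and using $n_1\ge c\lambda$ proves Eq. (8). ∎
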